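# Entrywise low-rank approximation with error 1+ε in polynomial time

Claude

*Autonomous unpublished manuscript*

**Abstract.** Given a matrix $A$ and a target rank $k$, we compute in polynomial time a matrix whose entrywise $\ell_p$ error is at most $1+\varepsilon$ times that of the best rank-$k$ matrix. For every $1\le p<\infty$ the output has rank $O_p((k/\varepsilon)^{\max\{1,2/p\}})$, independent of the dimensions of $A$. For $\ell_1$, the previous best polynomial-time factor with rank $\mathrm{poly}(k,\log nd)$ was $\tilde O(\sqrt k)$. We also obtain factor $1+\varepsilon$ for $\ell_\infty$ and for every even convex loss of polynomial growth, including the Huber loss. Finally, for every real $p\ge1$ we give a $(1+\varepsilon)$-approximation of rank at most $k$ in time $2^{\mathrm{poly}(k/\varepsilon)}$ times a fixed polynomial in the input length.

## 1. Introduction

For $A\in\mathbb R^{n\times d}$, let $\|A\|_p$ be the $\ell_p$ norm of its entries, and put
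$$\mathrm{OPT}=\min_{\operatorname{rank}L\le k}\|A-L\|_p .$$
The SVD solves the case $p=2$. The case $p=1$ is a standard worst-case formulation of robust PCA. It is NP-hard already for $k=1$ [GV18]. For general $k$ it is hard to approximate within almost polynomial factors unless NP has randomized quasipolynomial-time algorithms [Bha26]. It is therefore natural to allow either a larger output rank or a running time exponential in $k$.

### Previous results

**Polynomial time, larger rank.** This line of work began with Song, Woodruff and Zhong [SWZ17] and Chierichetti et al. [CGK+17], and it rests mainly on column subset selection. The best bounds I know are due to Mahankali and Woodruff [MW21] and to Woodruff and Yasuda [WY23].

| Loss | Previous factor | Previous rank | Rank here, with factor $1+\varepsilon$ |
|---|---|---|---|
| $\ell_1$ | $\tilde O(\sqrt k)$ [MW21] | $\tilde O(k\log d)$ | $O(k^2/\varepsilon^2)$ |
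| $\ell_p$, $1<p<2$ | $\tilde O(k^{1/p-1/2})$ [MW21] | $\tilde O(k\log d)$ | $O((k/\varepsilon)^{2/p})$ |
| $\ell_p$, $2<p<\infty$ | $1+\varepsilon$ [WY23] | $\tilde O(k^{p/2-2/p+1}\varepsilon^{-1-2/p}\log d)$ | $O(p^2k/\varepsilon)$ |
| $\ell_\infty$ | $O(\sqrt k)$ [WY23] | $O(k\log d)$ | $O(k\varepsilon^{-2}\log^2 nd)$ |
| Huber | $O(k)$ [WY23] | $\tilde O(k\log d)$ | $\mathrm{poly}(k\log(nd)/\varepsilon)$ |

For $\ell_1$ and $\ell_\infty$, selecting $\mathrm{poly}(k)$ columns cannot beat the factor $k^{1/2-o(1)}$ [SWZ17, WY23]. Question 2 of [MW21] asks for a polynomial-time $(1+\varepsilon)$-approximation of small rank for $\ell_1$ when $k$ grows. That paper answers it for $k\le\log^c n$, with $c>0$ a small constant.

**Time exponential in $k$.** Ban et al. [BBB+19] obtain rank $k$ in time $(nd)^{\mathrm{poly}(k/\varepsilon)}$, with factor $1+\varepsilon$ for $p<2$ and $3+\varepsilon$ for $p>2$. Anderson, Bakshi and Hopkins [ABH26] obtain $1+\varepsilon$ in the same time for even integers $p$, and leave odd $p$ open. Both papers assume polynomially bounded integer entries. For $p<2$, [MW21] obtains factor $1+\varepsilon$ in time $2^{\mathrm{poly}(k/\varepsilon)}+\mathrm{poly}(nd)$, but with rank $3k$.

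### New results

Randomized algorithms below succeed with probability at least $2/3$.

**Theorem 1.** Let $1\le p\le\infty$ and $0<\varepsilon\le 1/2$. In time polynomial in the input length and $1/\varepsilon$, one can compute $B$ with $\|A-B\|_p\le(1+\varepsilon)\mathrm{OPT}$ and
$$\operatorname{rank}B=\begin{cases}O\big((k/\varepsilon)^{2/p}\big)&1\le p<2,\\ O(p^2k/\varepsilon)&2\le p<\infty,\\ O\big(k\log(nd)\,(\varepsilon^{-2}+\log nd)\big)&p=\infty.\end{cases}$$
For $p=1$ the algorithm is deterministic.

**Theorem 2.** Fix a real number $p\ge1$. One can compute a matrix of rank at most $k$ whose error is at most

- (a) $O_p(k^{|1-2/p|})\cdot\mathrm{OPT}$, in polynomial time;
- (b) $(1+\varepsilon)\mathrm{OPT}$, in time $2^{(k/\varepsilon)^{O_p(1)}}$ times a polynomial in the input length.

No bound on the entries of $A$ is assumed.

**Theorem 3.** Let $g\not\equiv0$ be an even, convex, efficiently computable function with $g(0)=0$. Suppose that $g(\lambda x)\le\lambda^\alpha g(x)$ for all $x$ and all $\lambda\ge1$, where $\alpha\ge 1$ is a constant. Put $\Phi(M)=\sum_{ij}g(M_{ij})$. In polynomial time one can compute $B$ of rank $(k\log(nd)/\varepsilon)^{O_\alpha(1)}$ with
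$$\Phi(A-B)\le(1+\varepsilon)\min_{\operatorname{rank}L\le k}\Phi(A-L).$$

### Method and credit

The main case is $p<2$. The usual convex relaxation fails there. For example, the convex hull of the rank-one matrices of unit $\ell_1$ norm is the whole $\ell_1$ ball.

We instead *learn row and column weights*. We maintain a matrix $Z$, of any rank, whose error is already almost optimal, and we repeatedly shrink the tail of its weighted singular values. The current weights may be wrong for the optimal solution $L$ on some rows and columns. So we compare with a hybrid that equals $L$ where the weights are right and equals $Z$ elsewhere. This hybrid has error at most $\mathrm{OPT}$. Its tail is at most half the old tail plus $O(k^{1/p})\mathrm{OPT}$.

Several ingredients come from elsewhere:

- Weighted and truncated nuclear norms are used in matrix completion [SS10, HZY+13].
- Lemma 4(b) is a weak form of Russo's Hausdorff–Young inequality for kernels [Rus77]. Lemma 5 is a variant of regularized Lewis weights [BLL+21].
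- Rounding a factorization norm by random projection is standard for approximate rank [LS09].
- Theorem 2(b) uses exhaustive sampling [AKK99], and a warm start as in [MW21, ABH26].

## 2. Conventions

We write $M_i$ for a row and $M_{\cdot j}$ for a column of $M$, and $|x|$ for Euclidean length. The singular values are $\sigma_1(M)\ge\sigma_2(M)\ge\cdots$, padded with zeros. The rank-$s$ truncated SVD is $[M]_s$. The operator, Frobenius and nuclear norms are $\|\cdot\|_{\rm op}$, $\|\cdot\|_F$ and $\|\cdot\|_*$. The $\ell_p$ norm of the vector $(|M_i|)_i$ is $\|M\|_{p,2}$. The exponent conjugate to $p$ is $p'$, and $C$ denotes an absolute constant that may change from line to line.

Throughout, $L$ is an optimal matrix of rank at most $k$. It is used only in the analysis.

We describe the algorithms in exact arithmetic. As is customary, SVDs, Lewis bases and explicit convex programs are treated as polynomial-time primitives. For rational input, a nonzero $\mathrm{OPT}$ is at least $2^{-\mathrm{poly}(\text{input length})}$, so polynomially many bits of accuracy suffice.

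Let $f=\|A-[A]_k\|_F$. If $f=0$, we output $A$. Otherwise $f/\sqrt{nd}\le\mathrm{OPT}\le f\sqrt{nd}$. By trying $O(\varepsilon^{-1}\log nd)$ values and keeping the best output, we may assume that we know $\tau$ with
$$\mathrm{OPT}\le\tau\le(1+\varepsilon)\mathrm{OPT}.$$
It suffices to achieve error $(1+O(\varepsilon))\tau$.

It also suffices to bound the expected error of each randomized rounding. By Markov's inequality, the error is at most $1+\varepsilon$ times its expectation with probability $\Omega(\varepsilon)$. We repeat polynomially many times and keep the best outcome.

## 3. The case $1\le p<2$

Put $\theta=1/p-1/2\in(0,1/2]$. A *weighting* is a pair $w=(r,c)$ of strictly positive probability vectors, on the rows and on the columns. Define
$$M^w=\operatorname{diag}(r)^{-\theta}\,M\,\operatorname{diag}(c)^{-\theta}.$$
Call $M$ *$\lambda$-dominated* by $w$ if $\|M_i\|_p^p\le\lambda^pr_i$ and $\|M_{\cdot j}\|_p^p\le\lambda^pc_j$ for all $i,j$.

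### 3.1 Two lemmas on weights

**Lemma 4.**

- (a) $\|M\|_p\le\|M^w\|_F$ for every $M$.
- (b) If $M$ is $\lambda$-dominated by $w$, then $\sum_{a\le s}\sigma_a(M^w)\le2\lambda s^{1/p}$ for every integer $s\ge1$.

*Proof.* Let $\mu_{ij}=M_{ij}/(r_ic_j)^{1/p}$, so that $M^w_{ij}=\sqrt{r_ic_j}\,\mu_{ij}$. Under the probability measure $r\otimes c$, the $L_p$ norm of $\mu$ is $\|M\|_p$ and its $L_2$ norm is $\|M^w\|_F$. This proves (a).

For (b), scale so that $\lambda=1$. Then $\sum_jc_j|\mu_{ij}|^p\le1$ for all $i$, and $\sum_ir_i|\mu_{ij}|^p\le1$ for all $j$. Put $h=s^{1/p}$. Write $M^w=S+T$, where $S$ keeps the entries with $|\mu_{ij}|\le h$. Then $\|S\|_F^2\le h^{2-p}$.

For unit vectors $x,y$, apply Cauchy–Schwarz, with sums over the entries where $|\mu_{ij}|>h$:
$$|x^\top Ty|\le\Big(\sum x_i^2c_j|\mu_{ij}|\Big)^{1/2}\Big(\sum y_j^2r_i|\mu_{ij}|\Big)^{1/2}\le h^{1-p}.$$
Hence the top $s$ singular values of $M^w$ sum to at most $\sqrt s\,h^{1-p/2}+s\,h^{1-p}=2s^{1/p}$. ∎

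The *leverage scores* of a subspace are the numbers $|U_i|^2$, where $U$ is an orthonormal basis matrix of the subspace.

**Lemma 5.** Let $F\subseteq\mathbb R^n$ be a subspace of dimension at most $t$. Let $b\in\mathbb R^n$ be positive with $\sum_i b_i\le1/2$. In polynomial time one can find a probability vector $r\ge b$ such that the leverage scores $\ell_i$ of $\operatorname{diag}(r)^{-\theta}F$ satisfy $\ell_i\le2t\,r_i$.

*Proof.* Let $P$ be a basis matrix of $F$. Minimize
$$\phi(r)=\log\det\big(P^\top\operatorname{diag}(r)^{-2\theta}P\big)$$
over probability vectors $r\ge b$. By the Cauchy–Binet formula, $\phi$ is a log-sum-exp of convex functions, so it is convex.

We have $\partial_i\phi=-2\theta\ell_i/r_i$. At a minimizer there is therefore a number $\zeta$ with $\ell_i\le\zeta r_i$ for all $i$, and with equality whenever $r_i>b_i$. The indices with $r_i>b_i$ carry $r$-mass at least $1/2$. Thus $\zeta/2\le\sum_i\ell_i\le t$. ∎

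### 3.2 The algorithm

A *state* is a pair $(Z,w)$ with $\|A-Z\|_p\le\tau$. Its potential is
$$\nu(Z,w)=\sum_{a>4k}\sigma_a(Z^w)=\min_{\operatorname{rank}X\le4k}\|(Z-X)^w\|_*.$$
We start with $Z=A$ and uniform weights. Initially,
$$\nu\le(nd)^\theta\|A-L\|_*\le(nd)^\theta\|A-L\|_1\le\sqrt{nd}\,\tau .$$

Let $t=500k$. One round, starting from a state with potential $\nu>0$, consists of four steps.

1. Put $Y=A-Z$. Split $Z=H+G$, where $H^w=[Z^w]_t$. Let $G^w=\sum_as_au_av_a^\top$ be an SVD.
2. Put $e_i=\sum_as_a\,u_a(i)^2$ and
$$b_i=\frac16\Big(r_i+\frac{\|Y_i\|_p^p}{\tau^p}+\frac{e_i}{\nu}\Big).$$
Then $\sum_i b_i\le1/2$. Apply Lemma 5 to $b$ and the column space of $H$ to obtain $r'$. Obtain $c'$ in the same way from the transposes, and let $w'=(r',c')$.
3. Define $X$ by $X^{w'}=[H^{w'}]_{4k}$.
4. Let $Z'$ minimize $\|(Z'-X)^{w'}\|_*$ subject to $\|A-Z'\|_p\le\tau$. This is a convex program.

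**Proposition 6.** The new state satisfies $\nu(Z',w')\le\nu/2+Ck^{1/p}\tau$.

*Proof.* Write $\tilde M=M^{w'}$ and put $K=10^6$. Since $\operatorname{rank}X\le4k$, it suffices to exhibit a feasible $Z^*$ with $\|\tilde Z^*-\tilde X\|_*\le\nu/2+Ck^{1/p}\tau$.

**Step 1: a feasible hybrid.** Let $\Delta=A-L$. Start with $\mathcal I=[n]$ and $\mathcal J=[d]$. As long as it is possible, perform one of the following deletions:

- delete a row $i\in\mathcal I$ with $\sum_{j\in\mathcal J}|\Delta_{ij}|^p>K\tau^pr'_i$;
- delete a column $j\in\mathcal J$ with $\sum_{i\in\mathcal I}|\Delta_{ij}|^p>K\tau^pc'_j$.

At the end, let $\Omega$ be the complement of $\mathcal I\times\mathcal J$. Let $\omega=\sum_{i\notin\mathcal I}r'_i+\sum_{j\notin\mathcal J}c'_j$ be the deleted weight. Different deletions remove disjoint sets of entries, so
$$K\tau^p\omega\le\sum_\Omega|\Delta_{ij}|^p\le\tau^p .$$
In particular, $\omega\le1/K$. By the choice of $b$, the matrix $Y$ is $6^{1/p}\tau$-dominated by $w'$. Hence
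$$\sum_\Omega|Y_{ij}|^p\le6\tau^p\omega\le\sum_\Omega|\Delta_{ij}|^p .$$
Let $Z^*$ equal $L$ on $\mathcal I\times\mathcal J$ and equal $Z$ on $\Omega$. The last inequality gives $\|A-Z^*\|_p\le\|\Delta\|_p\le\tau$, so $Z^*$ is feasible.

Let $D_1,D_2$ be the coordinate projections onto $\mathcal I,\mathcal J$, and let $\bar D_1,\bar D_2$ be the complementary projections. The matrix
$$R=D_1(L-Z)D_2=D_1(Y-\Delta)D_2$$
is $2K\tau$-dominated by $w'$. Put $\Gamma=2K\tau k^{1/p}$. Lemma 4(b) gives
$$k\,\sigma_k(\tilde R)\le2\Gamma,\qquad\sum_{a\le5k}\sigma_a(\tilde R)\le10\Gamma.\tag{1}$$

**Step 2: the old tail $G$.** We have $r'\ge r/6$, $c'\ge c/6$ and $\theta\le1/2$. So passing from $w$ to $w'$ increases each singular value of any matrix by a factor of at most $6$. Thus $\beta:=\|\tilde G\|_{\rm op}$ satisfies $\beta\le6\nu/(t-4k)$, which gives
$$k\beta\le\nu/80.\tag{2}$$
Factor $G^w$ through the square roots of its singular values, and use $\|PQ\|_*\le\|P\|_F\|Q\|_F$. This gives
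$$\|\bar D_1G^w\|_*\le\Big(\sum_{i\notin\mathcal I}e_i\Big)^{1/2}\nu^{1/2}\le\nu\sqrt{6/K}.$$
The same bound holds for $G^w\bar D_2$. For any matrix $M$ we have $M-D_1MD_2=\bar D_1M+D_1M\bar D_2$. Therefore
$$\|\tilde G-D_1\tilde GD_2\|_*\le12\sqrt{6/K}\,\nu\le0.03\,\nu.\tag{3}$$

**Step 3: $\tilde H$ has few large singular values.** Let $\tilde H=U\Sigma V^\top$ be a compact SVD, and let $\sigma=\sigma_{4k+1}(\tilde H)$. The leverage bounds of Lemma 5 give
$$\|\bar D_1U\|_F^2\le2t/K,\qquad\|\bar D_2V\|_F^2\le2t/K.\tag{4}$$
Since $2t/K\le k/2$, at most $k$ eigenvalues of $U^\top\bar D_1U$ exceed $1/2$. So $|D_1Ux|\ge|x|/\sqrt2$ on a subspace of codimension at most $k$. By the max–min principle,
$$\sigma_j(D_1UM)\ge\sigma_{j+k}(M)/\sqrt2\quad\text{for all }M\text{ and }j.$$
The same holds for $D_2V$. Applying both bounds gives $\sigma_{2k}(D_1\tilde HD_2)\ge\sigma_{4k}(\Sigma)/2\ge\sigma/2$.

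On the other hand,
$$D_1\tilde HD_2=D_1\tilde LD_2-\tilde R-D_1\tilde GD_2,$$
and the first term on the right has rank at most $k$. Weyl's inequality gives $\sigma_{2k}(D_1\tilde HD_2)\le\sigma_k(\tilde R)+\beta$. With (1), we conclude that
$$k\sigma\le4\Gamma+2k\beta.\tag{5}$$

Let $N=H-X$. Then $\tilde N=U\Sigma'V^\top$ with $\|\Sigma'\|_{\rm op}\le\sigma$. By (4),
$$\|\bar D_1\tilde N\|_*\le\sigma\sqrt t\,\|\bar D_1U\|_F\le\sigma t\sqrt{2/K}\le k\sigma .$$
The same holds for $\tilde N\bar D_2$, so
$$\|\tilde N-D_1\tilde ND_2\|_*\le2k\sigma.\tag{6}$$

**Step 4: adding up.** Let $W=Z-X=N+G$. Then
$$Z^*-X=D_1(L-X)D_2+(W-D_1WD_2).$$
The first term has rank at most $5k$ and equals $R+D_1WD_2$. Its weighted nuclear norm is the sum of its top $5k$ weighted singular values. By (1), this is at most $10\Gamma+5k(\sigma+\beta)$. The second term is bounded by (3) and (6). Using (5) and then (2),
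$$\|\tilde Z^*-\tilde X\|_*\le10\Gamma+7k\sigma+5k\beta+0.03\nu\le38\Gamma+19k\beta+0.03\nu\le38\Gamma+\nu/2.\qquad∎$$

After $O(\log nd)$ rounds, or earlier if the potential reaches zero, we have a state with
$$\|A-Z\|_p\le\tau,\qquad\nu=\nu(Z,w)\le Ck^{1/p}\tau.\tag{7}$$
Each weight drops by a factor of at most $6$ per round, so all weights remain at least $1/\mathrm{poly}(nd)$.

### 3.3 Proof of Theorem 1 for $p<2$

Write $Z=X+W$, where $X^w=[Z^w]_{4k}$. If $W=0$, output $X$. Otherwise let $W^w=\sum_as_au_av_a^\top$ be an SVD, so that $\sum_a s_a=\nu$.

We use Maurey's sampling argument. Draw $m$ independent indices $a$ with probabilities $s_a/\nu$. Let $\hat W^w$ be the average of the corresponding matrices $\nu u_av_a^\top$. Then $\mathbb E\hat W=W$, and Lemma 4(a) gives
$$\mathbb E\|\hat W-W\|_p^2\le\mathbb E\|\hat W^w-W^w\|_F^2\le\nu^2/m .$$

For $1\le p\le2$ and real $y,z$,
$$|y+z|^p\le|y|^p+p\operatorname{sgn}(y)|y|^{p-1}z+2|z|^p .$$
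Indeed, the derivative of $|\cdot|^p$ changes by at most $2p|z|^{p-1}$ over a distance $|z|$. Apply this entrywise, with $y$ an entry of $A-Z$ and $z$ the corresponding entry of $W-\hat W$. The linear terms have mean zero, so
$$\mathbb E\|A-X-\hat W\|_p^p\le\tau^p+2(\nu^2/m)^{p/2}\le\tau^p\big(1+Ck\,m^{-p/2}\big).$$
Taking $m=\lceil(Ck/\varepsilon)^{2/p}\rceil$ proves the claim, with rank at most $4k+m$.

For $p=1$, take $\hat W^w=[W^w]_m$ instead. Then $\|W-\hat W\|_1\le\|W^w-\hat W^w\|_F\le\nu/\sqrt m\le\varepsilon\tau$, and no randomness is used. ∎

### 3.4 Proof of Theorem 2(a) for $p<2$

Starting from (7), write $Z=H+G$ with $H^w=[Z^w]_{5k}$. Then $\|G^w\|_F\le\nu/\sqrt k\le Ck^\theta\tau$. By Lemma 4(a), $\|A-H\|_p\le Ck^\theta\tau$.

Apply Lemma 5 to the column and row spaces of $H$, with lower bounds $r/2$ and $c/2$. Call the result $w'$, write $\tilde M=M^{w'}$, and let $\tilde H=U\Sigma V^\top$ be a compact SVD. We claim that for every $M$,
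$$\|U^\top\tilde MV\|_F\le(10k)^{2\theta}\|M\|_p .$$
To see this, let $\|S\|_F=1$ and put $f_{ij}=(USV^\top)_{ij}/\sqrt{r'_ic'_j}$. Under $r'\otimes c'$, the function $f$ has $L_2$ norm $1$ and $L_\infty$ norm at most $10k$. So its $L_{p'}$ norm is at most $(10k)^{2\theta}$. Hölder's inequality then gives $\langle\tilde M,USV^\top\rangle\le(10k)^{2\theta}\|M\|_p$, which proves the claim.

Now $H=L+(Z-L)-G$, where $\|Z-L\|_p\le2\tau$ and $\|\tilde G\|_F\le2\|G^w\|_F$. Hence $U^\top\tilde HV$ is within Frobenius distance $Ck^{2\theta}\tau$ of $U^\top\tilde LV$, which has rank at most $k$. Define $B$ by $\tilde B=[\tilde H]_k$. Lemma 4(a) gives $\|H-B\|_p\le Ck^{2\theta}\tau$, and so $\|A-B\|_p\le Ck^{2/p-1}\tau$. ∎

## 4. The case $2\le p\le\infty$

In this range the right relaxation is convex, and no weights have to be learned. Put $q=p$ if $p<\infty$, and $q=2+\ln(nd)$ if $p=\infty$. Define
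$$\gamma(M)=\min\{\|P\|_{p,2}\|Q\|_{p,2}:M=PQ^\top\}.$$
We have $\gamma(M)\le\beta$ exactly when there is a positive semidefinite matrix $\begin{pmatrix}S&M\\M^\top&T\end{pmatrix}$ in which the diagonals of $S$ and $T$ have $\ell_{p/2}$ norm at most $\beta$. This is a convex condition, and a solution yields the factorization.

**Lewis bases.** We use the theorem of Lewis [Lew78], and that of John for $p=\infty$. See [CP15, Tod16] for algorithms. Every $s$-dimensional subspace of $\mathbb R^n$ has a basis matrix $P$ and weights $u\ge0$ with $P^\top\operatorname{diag}(u)P=I_s$ such that:

- for $p<\infty$, $u_i=|P_i|^{p-2}$, and hence $\sum_i|P_i|^p=s$;
- for $p=\infty$, $|P_i|\le1$ for all $i$, and $\sum_iu_i=s$.

The matrix $P^\flat=P^\top\operatorname{diag}(u)$ is a left inverse of $P$. For all $x$ and $M$,
$$\|P\|_{p,2}\le s^{1/p},\qquad\|Px\|_p\le|x|,\qquad\|P^\flat M\|_F\le s^{1/2-1/p}\|M\|_{p,2}.\tag{8}$$
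For finite $p$, the second bound follows from $|P_ix|^p\le u_i(P_ix)^2|x|^{p-2}$. The third follows from $\|P^\flat M\|_F^2\le\sum_i u_i|M_i|^2$ and Hölder's inequality.

**Lemma 7 (rounding).** Given $M$ and $m\ge q$, one can sample $\hat M$ of rank at most $m$ with $\mathbb E\hat M=M$ and
$$\big(\mathbb E\|\hat M-M\|_p^q\big)^{1/q}\le C\sqrt{q/m}\;\gamma(M).$$

*Proof.* Take an optimal factorization $M=PQ^\top$ and independent standard Gaussian vectors $g_1,\dots,g_m$. Let $\hat M=\frac1m\sum_a(Pg_a)(Qg_a)^\top$.

Entry $(i,j)$ of $\hat M-M$ is an average of $m$ independent centered variables of subexponential norm at most $C|P_i||Q_j|$. By Bernstein's inequality, its $L_q$ norm is at most $C\sqrt{q/m}\,|P_i||Q_j|$. Sum the $q$th powers over all entries. For $p=\infty$, also use $(nd)^{1/q}\le e$. ∎

The next lemma shows that correcting an approximation $X$ costs only a factor $\sqrt k$, whatever the rank of $X$.

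**Lemma 8 (correction).** Suppose that $\|A-X\|_p\le\eta$, where $\eta\ge\tau$. One can find $M$, and $X_1$ with rows in the row space of $X$, such that
$$\|A-X_1-M\|_p\le\tau,\qquad\gamma(M)\le2\sqrt k\,\eta .$$

*Proof.* The constraints are convex, so we need only prove feasibility. Let $P$ be a Lewis basis of the column space of $L$. Put $X_1=PP^\flat X$ and $M=PP^\flat(L-X)$. Then $X_1+M=L$. Applying (8) to each column of $L-X$ gives
$$\gamma(M)\le k^{1/p}\cdot k^{1/2-1/p}\|L-X\|_p\le2\sqrt k\,\eta.\qquad∎$$

**Lemma 9 (compression).** Let $t\ge\max\{2k,q\}$. Suppose that $s=\operatorname{rank}X\le3t$ and $\|A-X\|_p\le\eta$, where $\eta\ge\tau$. One can find:

- (a) a matrix of rank at most $2t$ with error at most $C\sqrt q\,\eta$;
- (b) a matrix of rank at most $k$ with error at most $(1+2s^{1-2/p})\eta$.

*Proof.* Write $X=PSQ^\top$, where $P$ and $Q$ are Lewis bases of the column and row spaces of $X$. The matrix $P^\flat L(Q^\flat)^\top$ has rank at most $k$. Applying (8) first to each row and then to the whole matrix gives
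$$\|S-[S]_k\|_F\le\|P^\flat(X-L)(Q^\flat)^\top\|_F\le2s^{1-2/p}\eta .$$

For (a), this implies $\sigma_{t+1}(S)\le2s^{1-2/p}\eta/\sqrt{t-k}$. Hence
$$\gamma\big(P(S-[S]_t)Q^\top\big)\le s^{2/p}\sigma_{t+1}(S)\le9\sqrt t\,\eta .$$
Keep $P[S]_tQ^\top$, and round the remainder by Lemma 7 with $m=t$.

For (b), output $P[S]_kQ^\top$. It suffices to note that for every matrix $T$, (8) and Minkowski's inequality in $\ell_{p/2}$ give
$$\|PTQ^\top\|_p^2\le\|QT^\top\|_{p,2}^2\le\sum_a\|QT_a^\top\|_p^2\le\|T\|_F^2.\qquad∎$$

**Proof of Theorems 1 and 2(a) for $p\ge2$.** Let $t=\lceil C_1q^2k\rceil$, where $C_1$ is a large constant. Start with $X=[A]_k$, whose error is at most $\sqrt{nd}\,\tau$.

Suppose that $X$ has rank at most $3t$ and error at most $\eta$, where $\eta\ge\tau$. Compress it by Lemma 9(a), correct the result by Lemma 8, and round the correction by Lemma 7 with $m=t$. The new matrix has rank at most $3t$ and error at most
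$$\tau+C\sqrt{qk/t}\cdot\sqrt q\,\eta\le\tau+\eta/2 .$$
After $O(\log nd)$ rounds, $X$ has rank $O(q^2k)$ and error at most $3\tau$. Lemma 9(b) now proves Theorem 2(a).

For Theorem 1, apply Lemma 8 once more, so that $\gamma(M)\le6\sqrt k\,\tau$. Output $X_1+\hat M$. For $p=\infty$, take $m=\lceil Cqk/\varepsilon^2\rceil$ and use the triangle inequality.

For finite $p$, we use the 2-uniform smoothness of $L_p$ (see [BCL94]):
$$\|x+y\|^2\le\|x\|^2+2\langle J(x),y\rangle+(p-1)\|y\|^2,\qquad J(x)=\|x\|^{2-p}|x|^{p-1}\operatorname{sgn}x .$$
Apply it on the product of the probability space and the set of entries, with $x=A-X_1-M$ and $y=M-\hat M$. The linear term vanishes, because $x$ is deterministic and $\mathbb Ey=0$. Therefore
$$\big(\mathbb E\|A-X_1-\hat M\|_p^p\big)^{2/p}\le\tau^2(1+Cp^2k/m).$$
Take $m=\lceil Cp^2k/\varepsilon\rceil$. ∎

## 5. Rank at most $k$: proof of Theorem 2(b)

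In this section $\Lambda$ denotes an explicit quantity of size $(2k)^{O_p(1)}$, which may change from line to line. We write $x\lesssim y$ for $x\le\Lambda y$. These factors do not depend on the small parameter $\delta$, which we choose at the end. After adding zero rows, we may assume $n\ge2k$.

We use the following standard fact [DDH+09]. In polynomial time, one can find for any $s$-dimensional subspace of $\ell_p^n$ a *well-conditioned* basis matrix $P$, meaning that $|x|\le\|Px\|_p\le\mathrm{poly}(s)|x|$ for all $x$.

**Setup.** By Theorem 2(a), compute $B$ of rank at most $k$ with error $O_p(k)\mathrm{OPT}$. Let $Y=A-B$, and scale so that $\|Y\|_p=1$. Then $1/\Lambda\le\mathrm{OPT}\le1$. Write $B=PQ^\top$, where $P\in\mathbb R^{n\times k}$ is well-conditioned.

For the analysis, take a $2k$-dimensional subspace containing the columns of $P$ and of $L$. Take an Auerbach basis of its quotient by the span of $P$. Let the columns of $U\in\mathbb R^{n\times k}$ be norm-one lifts of this basis. Then $\|Px+Uy\|_p\ge\|y\|_\infty$ and $\|Uy\|_p\le\|y\|_1$. So the matrix $F=[P\ U]$ satisfies
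$$|z|\lesssim\|Fz\|_p\lesssim|z|,\qquad\|F\|_{p,2}\lesssim1 .$$

The algorithm does not know $U$. It does know the vectors $b_j=(Q_j,0)^\top\in\mathbb R^{2k}$, which satisfy $B_{\cdot j}=Fb_j$. Write $L_{\cdot j}=Fz_j$. The vectors $z_j$ lie in a $k$-dimensional subspace $T\subset\mathbb R^{2k}$. Since $\|L-B\|_p\le2$,
$$\sum_j|z_j-b_j|^p\lesssim1.\tag{9}$$

**Step 1: guess the subspace.** The vectors $b_j$ may be huge, so a Euclidean net would be too coarse. We use instead the known norm
$$\|v\|_B=\Big(\|v\|_p^p+\sum_j|\langle v,b_j\rangle|^p\Big)^{1/p}$$
on $\mathbb R^{2k}$. Let $N\in\mathbb R^{k\times2k}$ have orthonormal rows and kernel $T$. Since $Nb_j=N(b_j-z_j)$, inequality (9) shows that every row of $N$ has $\|\cdot\|_B$-norm at most $\Lambda$.

This norm is the $\ell_p$ norm of a linear image of $v$. So a grid in a well-conditioned basis gives a $\delta$-net of the radius-$\Lambda$ ball, of size $(\Lambda/\delta)^{2k}$. We enumerate all $k$-tuples of net points. We may thus assume that we know a matrix $N'$ whose rows are within $\delta$ of those of $N$ in $\|\cdot\|_B$.

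For $\delta\le1/\Lambda$, the least singular value of $N'$ is at least $1/2$. We discard guesses that fail this test. Then $T'=\ker N'$ has dimension $k$, and
$$\operatorname{dist}(z_j,T')\le2|N'z_j|\le2|(N'-N)b_j|+2|(N'-N)(z_j-b_j)| .$$
Consequently $\sum_j\operatorname{dist}(z_j,T')^p\lesssim\delta^p$.

Let $z_j^*\in T'$ minimize $\|A_{\cdot j}-Fz\|_p$, and let $Z^*$ be the matrix with these columns. Then
$$\|A-FZ^*\|_p\le\mathrm{OPT}+\Lambda\delta .$$
Comparing $z^*_j$ with the point of $T'$ nearest to $b_j$ shows that $\|F(z_j^*-b_j)\|_p\lesssim\|Y_{\cdot j}\|_p+\operatorname{dist}(b_j,T')$. Hence, for a suitable explicit $\Lambda\ge1$,
$$|z_j^*-b_j|\le\rho_j:=\Lambda\big(\|Y_{\cdot j}\|_p+\operatorname{dist}(b_j,T')\big).$$
By (9) and the bound on the distances from $z_j$ to $T'$, we have $\sum_j\rho_j^p\lesssim1$. The algorithm knows the convex sets
$$\mathcal K_j=\{z\in T':|z-b_j|\le\rho_j\},$$
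and $z_j^*\in\mathcal K_j$.

**Step 2: discretize the unknown factor.** Define a known probability distribution on the rows by
$$\pi_i=\tfrac12\Big(\|Y_i\|_p^p+|P_i|^p/\|P\|_{p,2}^p\Big).$$
Call row $i$ *bad* if $|U_i|>\pi_i^{1/p}/\delta$. The bad rows have total $\pi$-mass at most $\delta^p\|U\|_{p,2}^p\lesssim\delta^p$.

Define $U'$ as follows. Set the bad rows to zero. In every other row, round each coordinate of $U_i$ toward zero to a multiple of $\delta\pi_i^{1/p}$. Each $U'_i$ then lies in a known set of at most $(3/\delta^2)^k$ vectors. The matrix $F'=[P\ U']$ satisfies
$$F'b_j=Fb_j,\qquad|F'_i|\lesssim\pi_i^{1/p}/\delta,\qquad\|F'\|_{p,2}\lesssim1 .$$

On a row that is not bad, replacing $F$ by $F'$ changes entry $(i,j)$ of $FZ^*$ by
$$|(F'_i-F_i)(z_j^*-b_j)|\lesssim\delta\pi_i^{1/p}\rho_j .$$
On a bad row, the new residual has entries $Y_{ij}-(P_i,0)(z_j^*-b_j)$. Their $p$th powers sum to at most $\Lambda\pi_i$. Together these give
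$$\|A-F'Z^*\|_p\le\mathrm{OPT}+\Lambda\delta.\tag{10}$$
Rows with $\pi_i=0$ vanish in $A$, $Y$ and $F'$, so we ignore them.

**Step 3: sample rows.** Draw $i_1,\dots,i_m$ independently from $\pi$, where $m=\lceil\delta^{-2\max\{2,p\}}\rceil$. Put
$$\varphi_{ij}(z)=|Y_{ij}-F'_i(z-b_j)|^p-|Y_{ij}|^p,\qquad f_j=\sum_i\varphi_{ij},\qquad\hat f_j=\frac1m\sum_{a=1}^m\frac{\varphi_{i_aj}}{\pi_{i_a}} .$$
Then $f_j(z)=\|A_{\cdot j}-F'z\|_p^p-\|Y_{\cdot j}\|_p^p$ and $\mathbb E\hat f_j=f_j$.

For $z\in\mathcal K_j$, regard $\varphi_{ij}$ as a function of the scalar $F'_i(z-b_j)$. It vanishes at zero and has Lipschitz constant
$$\lambda_{ij}=p\,(|Y_{ij}|+|F'_i|\rho_j)^{p-1}.$$
Let $\xi_{ij}=\lambda_{ij}|F'_i|/\pi_i$, and let $\epsilon_a$ be independent random signs. Symmetrization and the contraction principle [LT91, Theorem 4.12] each cost a factor of $2$, and give
$$\mathbb E\sup_{\mathcal K_j}|\hat f_j-f_j|\le\frac{4\rho_j}m\,\mathbb E\Big|\sum_a\epsilon_a\frac{\lambda_{i_aj}F'_{i_a}}{\pi_{i_a}}\Big|\le\frac{4\rho_j}m\,\mathbb E\Big(\sum_a\xi_{i_aj}^2\Big)^{1/2}.$$

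The bound on $|F'_i|$ implies
$$\xi_{ij}\lesssim\delta^{-1}\Big(\frac{(|Y_{ij}|+|F'_i|\rho_j)^p}{\pi_i}\Big)^{1-1/p}.$$
Since $\|Y_{\cdot j}\|_p\le\rho_j$ and $\|F'\|_{p,2}\lesssim1$, it follows that $\|\xi_{\cdot j}\|_{L_{p'}(\pi)}\lesssim\delta^{-1}\rho_j^{p-1}$. This includes $p=1$, where it is a bound on the supremum.

Let $h=\min\{2,p'\}$, so that $1-1/h=1/\max\{2,p\}$. Then
$$\mathbb E\Big(\sum_a\xi_{i_aj}^2\Big)^{1/2}\le\mathbb E\Big(\sum_a\xi_{i_aj}^h\Big)^{1/h}\le m^{1/h}\|\xi_{\cdot j}\|_{L_{p'}(\pi)} .$$
Hence $\mathbb E\sup_{\mathcal K_j}|\hat f_j-f_j|\lesssim\delta\rho_j^p$. By Markov's inequality, with probability at least $0.9$,
$$\sum_j\sup_{\mathcal K_j}|\hat f_j-f_j|\lesssim\delta.\tag{11}$$

**Step 4: enumerate and solve.** The functions $\hat f_j$ depend on $U'$ only through its sampled rows. Enumerate all possibilities for these rows, of which there are at most $(3/\delta^2)^{km}$. For each possibility:

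1. Minimize the convex function $\hat f_j$ over $\mathcal K_j$, for every $j$.
2. Let $\hat Z$ have these minimizers as its columns. They lie in $T'$, so $\operatorname{rank}\hat Z\le k$.
3. Minimize $\|A-M\hat Z\|_p$ over $M\in\mathbb R^{n\times2k}$.

Output the best product $M\hat Z$ found. For the correct guesses, (10) and (11) give
$$\|A-M\hat Z\|_p^p\le\|A-F'\hat Z\|_p^p\le\|A-F'Z^*\|_p^p+\Lambda\delta\le\mathrm{OPT}^p+\Lambda\delta .$$
Since $\mathrm{OPT}\ge1/\Lambda$, the choice $\delta=\varepsilon/(2k)^{O_p(1)}$ gives factor $1+\varepsilon$. There are $2^{(k/\varepsilon)^{O_p(1)}}$ guesses in total, and each takes polynomial time. ∎

## 6. Convex losses: proof of Theorem 3

The hypotheses imply that $g$ is strictly increasing and unbounded on $[0,\infty)$. They also imply the approximate triangle inequality $g(x_1+\dots+x_t)\le t^{\alpha-1}\sum_a g(x_a)$.

We start from the algorithm of Song, Woodruff and Zhong [SWZ19] (see also [WY23, §1.1.1]). It applies to any monotone loss that has a constant-factor regression algorithm. In polynomial time it returns a matrix of rank $O(k\log d)$. Its approximation factor is $O(k\log 2k)$ times the constant in the approximate triangle inequality for $2k+1$ terms.

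In our setting regression is a convex program. So we obtain $X_0$ of rank $O(k\log d)$ with
$$E:=\Phi(A-X_0)\le\kappa\,\mathrm{OPT}_g,\qquad\kappa=(2k)^{O(\alpha)},$$
where $\mathrm{OPT}_g$ is the optimal rank-$k$ loss. Assume $E>0$. Put $Y=A-X_0$ and $s=k+\operatorname{rank}X_0$. Some matrix of rank at most $s$ approximates $Y$ with loss $\mathrm{OPT}_g$.

**Reduction to blocks.** Let $\eta\in(0,1)$ be a small parameter. Approximate by zero all rows of $Y$ with loss at most $\eta E/n$, and all columns with loss at most $\eta E/d$. This costs at most $2\eta E$.

Partition the remaining rows into at most $\ell=O(\log(nd/\eta))$ classes, so that losses within a class differ by a factor of at most $2$. Do the same for the columns. We treat each of the at most $\ell^2$ blocks $\mathcal I\times\mathcal J$ separately.

Let $Y'$ be such a block of $Y$. Each of its rows has loss at most $2E/|\mathcal I|$, and each column has loss at most $2E/|\mathcal J|$.

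**A bounded near-optimal solution.** Let $R$ be a best approximation to $Y'$ of rank at most $s$. Zeroing a row of $R$ does not increase its rank. So each row of $Y'-R$ has loss at most that of the same row of $Y'$. By convexity, each row of $R/2$ then has loss at most $2E/|\mathcal I|$. The analogous statement holds for columns.

Define $h>0$ by
$$g(h/2)=\frac{2E}{\eta|\mathcal I||\mathcal J|}.$$
In each row and each column of $R$, at most an $\eta$ fraction of the entries exceed $h$ in absolute value.

While some surviving entry has $|R_{ij}|>(s+1)h$, call it a *pivot*. Delete all rows $i'$ with $|R_{i'j}|>h$ and all columns $j'$ with $|R_{ij'}|>h$. If there were $s+1$ pivots, they would form the diagonal of an $(s+1)\times(s+1)$ submatrix whose other entries are at most $h$ in absolute value. That submatrix would be strictly diagonally dominant, contradicting $\operatorname{rank}R\le s$. So there are at most $s$ pivots.

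Zero out the deleted rows and columns of $R$ to obtain $R'$. Then
$$\operatorname{rank}R'\le s,\qquad\|R'\|_\infty\le(s+1)h,\qquad\Phi(Y'-R')\le\Phi(Y'-R)+4s\eta E .$$

**Solving a block.** Use the norm $\gamma$ of Section 4 with $p=\infty$. Writing $R'=PP^\flat R'$ and applying (8) gives $\gamma(R')\le\sqrt s\,(s+1)h$. Minimize $\Phi(Y'-M)$ subject to this bound on $\gamma(M)$. This is a convex program.

By Lemma 7, we can round $M$ to a matrix $\hat M$ of rank $O(s^3\varepsilon^{-2}\eta^{-4}\log nd)$ with $\|M-\hat M\|_\infty\le\varepsilon\eta^2h/2$. For $|y|\le\varepsilon\eta^2h/2$, convexity and the growth condition give
$$g(x+y)\le(1-\varepsilon)\,g\Big(\frac x{1-\varepsilon}\Big)+\varepsilon\, g\Big(\frac y\varepsilon\Big)\le(1-\varepsilon)^{-\alpha}g(x)+\eta^2g(h/2).$$
Summing over the block,
$$\Phi(Y'-\hat M)\le(1-\varepsilon)^{-\alpha}\big(\Phi(Y'-R)+4s\eta E\big)+2\eta E .$$

**Conclusion.** Output $X_0$ plus the sum of the block solutions. The optimal block losses sum to at most $\mathrm{OPT}_g$. So the total loss is at most
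$$(1-\varepsilon)^{-\alpha}\big(\mathrm{OPT}_g+8s\ell^2\eta E\big).$$
Choose $\eta=1/\mathrm{poly}(s\kappa\log(nd)/\varepsilon)$ so that $s\ell^2\eta\kappa\le\varepsilon$. The loss is then $(1+O_\alpha(\varepsilon))\mathrm{OPT}_g$. The rank is $O(\ell^2s^3\varepsilon^{-2}\eta^{-4}\log nd)$. Rescaling $\varepsilon$ completes the proof. ∎

## 7. What remains open

I do not know whether the exponent $2/p$ in Theorem 1 is necessary. In particular, a polynomial-time constant-factor approximation for $\ell_1$ with rank $\tilde O(k)$ remains open. The outputs here are not restricted to the span of a few input columns. So the results bypass, but do not settle, the questions in [WY23] that concern column subsets specifically.
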